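\documentclass[11pt, reqno, oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cdim}{Confdim}

\begin{document}
\title{Sphere packings of amenable and hyperbolic groups\\ in the optimal dimension}
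\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finitely generated amenable groups that are quasi-isometric to a bounded degree tangency graph of a sphere packing in $\R^d$, $d\ge 3$. They are the groups of polynomial growth of degree less than $d$, together with the groups that are virtually $\Z^d$. For packings with bounded overlap, we show that a one-ended hyperbolic group can be packed in $\R^d$ exactly when its conformal dimension is less than $d$. The critical dimension is handled by an equi-integrability argument from the theory of quasiconformal mappings. In particular, the Heisenberg group can be packed in $\R^5$ but not in $\R^4$, and the complex hyperbolic plane does not embed coarsely in real hyperbolic $5$-space.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{sphere packing} in $\R^d$ is a family of disjoint open balls $B_v=B(z_v,r_v)$. Its \emph{tangency graph} joins $v$ and $w$ when the closures of $B_v$ and $B_w$ meet. All graphs in this paper are infinite, connected, and of bounded degree. More generally, a \emph{quasi-packing} of a graph $G$ in $\R^d$ is a family of open balls $B_v=B(z_v,r_v)$, indexed by the vertices, such that for some $N<\infty$ no point lies in more than $N$ of the balls and
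\begin{equation}\label{eq:quasi}
\dist(B_v,B_w)\le N\min\{r_v,r_w\}\quad\textrm{whenever $v$ and $w$ are adjacent;}
\end{equation}
compare \cite{MTTV,Lee}. The ratios $r_v/r_w$ need not be bounded. We say that a finitely generated group \emph{quasi-packs} in $\R^d$ if some graph quasi-isometric to it has a quasi-packing in $\R^d$. Finally, a map from a graph to a metric space is \emph{regular} \cite{BST} if it is Lipschitz and the number of vertices mapped into a unit ball is uniformly bounded. Quasi-isometries and coarse embeddings are regular.

By Koebe's theorem, every finite planar graph is the tangency graph of a packing in $\R^2$. Benjamini--Schramm \cite{BS} took up the problem of deciding which infinite graphs, and in particular which Cayley graphs, can be packed in $\R^d$; see also Benjamini--Curien \cite{BC}. A closely related problem is to decide which groups have regular maps to the real hyperbolic space $\HH^{d+1}$. The main known obstructions are the following.
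\begin{enumerate}
\item Finite packings have separators of size $O(n^{1-1/d})$, by Miller--Teng--Thurston--Vavasis \cite{MTTV}.
\item Nonlinear potential theory excludes $\Z^{d+1}$ and the cocompact lattices of $\HH^{d+1}$ \cite{BS}. Pansu \cite{Pa21} extended this to inequalities for the growth degree of nilpotent groups and for the critical exponent of the $\ell^p$-cohomology of hyperbolic groups.
\item Poincar\'e profiles are monotone under regular maps, by Hume--Mackay--Tessera \cite{HMT1,HMT2}. An amenable group with a regular map to $\HH^{d+1}$ is virtually nilpotent, by Tessera \cite{Te}.
\end{enumerate}
These results do not decide the case where the dimension of the group equals $d$. For instance, the integer Heisenberg group and $\Z^4$ have the same growth and the same Poincar\'e profiles, and both are $4$-parabolic. In the other direction, the embedding theorems of Assouad (see \cite{Hei}), Bonk--Schramm \cite{BoS}, Krauthgamer--Lee \cite{KL}, and Naor--Neiman \cite{NN} apply to these groups, but do not reach the dimension suggested by the obstructions.

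We close both gaps for amenable groups.

\begin{theorem}\label{thm:main}
Let $d\ge 2$ and let $\Gamma$ be an infinite, finitely generated amenable group. The following are equivalent:
\begin{itemize}
\item[(1)] $\Gamma$ quasi-packs in $\R^d$;
\item[(2)] there is a regular map $\Gamma\to\HH^{d+1}$;
\item[(3)] there is a regular map $\Gamma\to\R^d$;
\item[(4)] $\Gamma$ has polynomial growth of degree at most $d-1$, or $\Gamma$ is virtually $\Z^d$.
\end{itemize}
If $d\ge 3$, they are also equivalent to:
\begin{itemize}
\item[(5)] $\Gamma$ is quasi-isometric to the tangency graph of a sphere packing in $\R^d$.
\end{itemize}
\end{theorem}

For hyperbolic groups, the growth degree is replaced by the Ahlfors regular conformal dimension of the boundary.

\begin{theorem}\label{thm:hyperbolic}
Let $d\ge 2$. A one-ended hyperbolic group $\Gamma$ quasi-packs in $\R^d$ if and only if $\Cdim\partial\Gamma<d$. In this case there is also a regular map $\Gamma\to\HH^{d+1}$.
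\end{theorem}

\begin{remark}
The bound on the growth degree by $d$ is essentially contained in the works cited above. What is new in Theorem \ref{thm:main}, as far as we know, is the rigidity in degree $d$ and the existence in every degree below $d$. If all balls have the same size, the rigidity follows quickly from Pansu's differentiation theorem \cite{Pa89}. The difficulty is that the radii are not controlled.
\end{remark}

\begin{remark}
Both theorems classify groups up to quasi-isometry, and do not say which individual Cayley graphs are tangency graphs. In Theorem \ref{thm:hyperbolic} we construct quasi-packings only. Groups that are neither amenable nor hyperbolic are not treated.
\end{remark}

Our starting point is the method of Lahti--Zhou \cite{LZ} for the Sobolev regularity of quasiconformal mappings. They cover the domain by balls whose images contain round balls of bounded overlap. Young's inequality then bounds the resulting discrete gradients in terms of a measure on the target, and this measure can be chosen freely. In place of a bound in a reflexive space, they prove that the gradients are \emph{equi-integrable} in $L^1$.

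A packing supplies the same data, with the radii playing the role of the gradient. For a regular map to $\HH^{d+1}$ the natural $\ell^d$ bound can fail, but equi-integrability survives because $d>1$. We use the freedom in the target measure twice. First we move the spherical measure by a M\"obius transformation, so that the image of a large ball of the group is spread out. Then we restrict the measure to a small neighborhood of the image of a set on which the map is Lipschitz. Equi-integrability prevents the gradient from escaping this set. In the limit we obtain a Lipschitz map from a subset of the asymptotic cone onto a set of positive measure in the $d$-sphere, and this forces the cone to be abelian. The packings themselves come from a separate multiscale construction, which uses the local lemma in the spirit of \cite{KL,NN}.

As a consequence we find all rank one symmetric spaces that map regularly to a given real hyperbolic space. Let $X$ be the hyperbolic $n$-space over the real, complex, quaternionic or octonionic numbers, let $k\in\{1,2,4,8\}$ be the dimension of that algebra, and put $Q(X):=nk+k-2$. A regular map from $X$ means one from a graph quasi-isometric to $X$.

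\begin{corollary}\label{cor:rank one}
Let $d\ge2$. There is a regular map $X\to\HH^{d+1}$ if and only if $Q(X)<d$ or $X=\HH^{d+1}$. In particular, complex hyperbolic $n$-space, $n\ge 2$, has no coarse embedding in $\HH^{2n+1}$.
\end{corollary}

The necessity of $Q(X)\le d$ was known \cite{HMT1,Pa21}.

Section \ref{sec:notation} collects definitions and the results that we quote. Section \ref{sec:counting} contains the counting lemma on which all our obstructions rest. We prove the rigidity part of Theorem \ref{thm:main} in Section \ref{sec:main} and the existence part in Section \ref{sec:construction}. Theorem \ref{thm:hyperbolic}, Corollary \ref{cor:rank one} and some examples are in Section \ref{sec:examples}.

\section{Notation and definitions}\label{sec:notation}

The letters $C,c$ denote positive constants that may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$. We identify a finitely generated group $\Gamma$ with one of its Cayley graphs. The word length is $|x|$, and $\Gamma_R:=\{x\colon |x|\le R\}$. The edge boundary of $A\subset\Gamma$ is $\partial A$.

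Unless stated otherwise, $\HH:=\HH^{d+1}$ is the Poincar\'e ball in $\R^{d+1}$. Its boundary sphere is $S$, with surface measure $\sigma$. Hyperbolic distance is written $d_\HH$, whereas $|\cdot|$ and $\dist$ are Euclidean. Recall that $1-|p|\asymp e^{-d_\HH(0,p)}$.

The following notion is a variant of the coarse wirings of Barrett--Hume \cite{BH}. It covers both quasi-packings and regular maps.

\begin{definition}
Let $F$ map the vertex set $V$ of a graph to $\HH$. For an edge $e=vw$, let $[e]$ be the geodesic segment from $F(v)$ to $F(w)$. We call $F$ a \emph{wiring} if for some $N$, every hyperbolic ball of radius $1$ meets $[e]$ for at most $N$ edges $e$. We put
\[
\rho(e):=\max_{p\in[e]}(1-|p|),\qquad \rho(v):=\max_{e\ni v}\rho(e).
\]
The wiring has \emph{finite energy} if $\sum_e\rho(e)^d<\infty$.
\end{definition}

Every regular map to $\HH$ is a wiring. If $F$ is a wiring and $h$ is an isometry of $\HH$, then $hF$ is a wiring with the same $N$. The function $\rho$ serves as a discrete upper gradient:
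\begin{equation}\label{eq:gradient}
1-|F(v)|\le\rho(v)\quad\textrm{and}\quad |F(v)-p|\le C\rho(v)\quad\textrm{for all }p\in[e],\ e\ni v.
\end{equation}
Indeed, let $p_0$ be the point of $[e]$ nearest to $0$, and let $p\in[e]$ with $d_\HH(p_0,p)=s$. The angle at $p_0$ between $0$ and $p$ is at least $\pi/2$, so $\cosh d_\HH(0,p)\ge\cosh d_\HH(0,p_0)\cosh s$. Hence $1-|p|\le Ce^{-s}\rho(e)$. Integrating in $s$, we see that $[e]$ has Euclidean length at most $C\rho(e)$.

We will use the following results of Gromov \cite{Gr} and Pansu \cite{Pa83,Pa89}.

\begin{theorem}\label{thm:nilpotent}
Suppose that $\#\Gamma_R\le CR^d$ for all $R\ge1$. Then $\Gamma$ has a torsion-free nilpotent subgroup of finite index, and $\#\Gamma_R\asymp R^D$ for an integer $D\le d$.

If $\Gamma$ is torsion-free and nilpotent, then $\Gamma$ with the word metric divided by $R$ converges as $R\to\infty$, in the pointed Gromov--Hausdorff sense, to a Carnot group $(\GG,d_\GG)$ with Ahlfors $D$-regular Haar measure. If $\Gamma$ is not abelian, then $\dim\GG/[\GG,\GG]<D$.

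If $\phi\colon\GG\to\R^n$ is Lipschitz, then for almost every $x$ there is a continuous homomorphism $L_x\colon\GG\to\R^n$ with $|\phi(xy)-\phi(x)-L_x(y)|=o(d_\GG(1,y))$ as $y\to 1$.
\end{theorem}

Next we recall McDiarmid's inequality \cite{McD} and the Lov\'asz local lemma \cite{AS}.

\begin{lemma}\label{lem:probability}
\textup{(a)} Suppose that a function of at most $n$ independent random variables changes by at most $b$ when one variable is changed. Then it exceeds its mean by $t>0$ or more with probability at most $\exp(-2t^2/(nb^2))$.

\textup{(b)} Consider finitely many events, each determined by a set of variables from an independent family. Suppose that each event has probability at most $p$ and shares variables with at most $\Delta$ others. If $ep(\Delta+1)\le1$, then with positive probability none of the events occurs.
\end{lemma}

Let $(Z,d_Z)$ be a compact metric space with $\diam Z<1$, and let $L\ge2$. We denote by $N_k$, $k\ge0$, a maximal subset of $Z$ with mutual distances at least $L^{-k}$. The \emph{hyperbolic filling} of $Z$ has vertices $(k,x)$ with $x\in N_k$. Two distinct vertices $(k,x)$ and $(k',x')$ are adjacent when $|k-k'|\le1$ and $d_Z(x,x')\le 2(L^{-k}+L^{-k'})$.

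Now let $\Gamma$ be a one-ended hyperbolic group and $Z=\partial\Gamma$. The number $\Cdim\partial\Gamma$ is the infimum of those $s$ for which some Ahlfors $s$-regular metric on $Z$ is quasisymmetrically equivalent to a visual metric. For every such metric and every $L\ge 2$, the filling has bounded degree and is quasi-isometric to $\Gamma$; see \cite{BoS,BP,CP}.

Take a visual metric, $L=2$, and $\delta>0$. Let $M_p(k)$ be the infimum of $\sum_{x\in N_k}w(x)^p$ over all $w\colon N_k\to[0,\infty)$ such that
\[
\sum_{x\in N_k\colon B(x,2^{-k})\cap\gamma\ne\emptyset}w(x)\ge1
\]
for every curve $\gamma$ in $Z$ of diameter at least $\delta$. The next theorem combines Bourdon--Kleiner \cite[Section 3]{BK}, who bound $M_p(k)$ from below at the critical exponent, with Carrasco Piaggio \cite{CP}, who identifies that exponent.

\begin{theorem}\label{thm:modulus}
If $\delta$ is small enough, $p>1$, and $M_p(k)\to0$ as $k\to\infty$, then $p>\Cdim\partial\Gamma$.
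\end{theorem}

\emph{From now on $d\ge2$ is fixed. Constants attached to a wiring depend only on $d$, $N$ and the graph, so they do not change when the wiring is composed with an isometry of $\HH$.}

\section{Counting lemma}\label{sec:counting}

We first check that packings give wirings.

\begin{lemma}\label{lem:packing to wiring}
A graph with a quasi-packing in $\R^d$ has a wiring of finite energy.
\end{lemma}

\begin{proof}
Use the upper half-space model, with $(0,1)$ corresponding to the center of the ball, and put $F(v):=(z_v,r_v)$. Consider an edge $e=vw$ with $r_w\le r_v$, and let $q$ be the point of $\overline{B_v}$ nearest to $z_w$. By \eqref{eq:quasi} we have $|q-z_w|\le(N+1)r_w$. Thus $F(v)$ and $F(w)$ lie within bounded hyperbolic distance of $(q,r_v)$ and $(q,r_w)$, respectively. By convexity of the hyperbolic distance, each point of $[e]$ lies within bounded distance of a point $(q,t)$ with $r_w\le t\le r_v$. For each such $t$, the set $B_v\cap B(q,2t)$ contains a ball $B'$ of radius $t$.

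Suppose that $[e]$ meets the hyperbolic unit ball centered at $(z,s)$. Then we can take $t\asymp s$, and $|q-z|\le Cs$. So $B_v\cap B(z,Cs)$ has volume at least $cs^d$. By bounded overlap this happens for at most $C$ vertices $v$, and hence for at most $C$ edges. Thus $F$ is a wiring.

Next take the $t$ corresponding to the point of $[e]$ nearest to $(0,1)$. Since $\cosh d_\HH((0,1),(q,t))=(1+|q|^2+t^2)/(2t)$, we get
\[
\rho(e)^d\le \frac{Ct^d}{(1+|q|^2+t^2)^d}\le C\int_{B'}\frac{dx}{(1+|x|^2)^d}\le C\int_{B_v}\frac{dx}{(1+|x|^2)^d}.
\]
The weight is integrable over $\R^d$, and the overlap and the degrees are bounded. Summing over $e$ shows that the energy is finite.
\end{proof}

\begin{lemma}\label{lem:pullback}
Let $q\colon G'\to G$ be a regular map of graphs and let $F$ be a wiring of $G$. Then $F\circ q$ is a wiring of $G'$. It has finite energy if $F$ does.
\end{lemma}

\begin{proof}
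For each edge $e'=v'w'$ of $G'$, choose a walk in $G$ from $q(v')$ to $q(w')$, of positive and uniformly bounded length. Since $q$ is regular, each edge of $G$ occurs in at most $C$ of these walks. Geodesic triangles in $\HH$ are uniformly thin, so $[e']$ lies within bounded distance of the union of the segments $[e]$ over the edges $e$ of its walk. This gives the first claim. It also gives $\rho(e')\le C\max_e\rho(e)$, with the maximum over that walk, and the second claim follows.
\end{proof}

The next lemma is our counterpart of the disjoint image and Young inequality steps of \cite{LZ}. Part (a) compares the gradient with the target measure near an arbitrary set, and part (b) is the equi-integrability.

\begin{lemma}\label{lem:counting}
Let $F\colon V\to\HH$ be a wiring.

\textup{(a)} If $0<t<1$ and $t<\rho(v)\le2t$ for all $v\in A\subset V$, then
\[
t^d\,\#A\le C\sigma\big(\{\xi\in S\colon\dist(\xi,F(A))\le Ct\}\big).
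\]

\textup{(b)} If $\lambda$ is a finite measure on $V$ with $\lambda(\{v\})\le\eps$ for all $v$, then
\[
\int\rho\,d\lambda\le C\eps^{1/d}\lambda(V)^{1-1/d}.
\]
In particular, for every finite $A\subset V$,
\begin{equation}\label{eq:equi}
\sum_{v\in A}\rho(v)\le C(\#A)^{1-1/d}.
\end{equation}
\end{lemma}

\begin{proof}
(a) For $v\in A$, choose an edge $e\ni v$ and a point $p_v\in[e]$ with $1-|p_v|=\rho(v)$. Put $D_v:=\{\xi\in S\colon|\xi-p_v|\le3t\}$. Then $\sigma(D_v)\ge ct^d$, and by \eqref{eq:gradient} every point of $D_v$ is within distance $Ct$ of $F(v)$.

If $\xi\in D_v$, then $p_v$ and $(1-t)\xi$ lie in the ball $\{|p|\le1-t\}$ at Euclidean distance at most $4t$. So their hyperbolic distance is at most $8$. As $F$ is a wiring, $\xi$ belongs to at most $C$ of the sets $D_v$. Summing their measures gives the claim.

(b) By (a), at most $Ct^{-d}$ vertices satisfy $t<\rho(v)\le 2t$, for any $t>0$. Hence
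\[
\int\rho\,d\lambda\le t\lambda(V)+C\eps\sum_{j=0}^\infty(2^jt)^{1-d}\le t\lambda(V)+C\eps t^{1-d},
\]
where we used $d>1$. Choose $t=(\eps/\lambda(V))^{1/d}$.
\end{proof}

Finally we need a normalization that goes back to Hersch \cite{Her}. A version of it was used for packings in \cite{MTTV}.

\begin{lemma}\label{lem:balance}
Let $\lambda$ be a finitely supported probability measure on $\HH$. There is an isometry $h$ with $\int h(p)\,d\lambda(p)=0$ in $\R^{d+1}$. Every closed hyperbolic ball that contains the support of $\lambda$ also contains $h^{-1}(0)$.
\end{lemma}

\begin{proof}
For $a\in\HH$, let $h_a$ be the hyperbolic translation taking $0$ to $a$ along the line through these points. Since $d_\HH(h_a(p),a)=d_\HH(p,0)$, we have $h_a(p)\to\xi$ as $a\to\xi\in S$. So $a\mapsto\int h_a\,d\lambda$ extends to a continuous self-map of the closed ball that fixes $S$ pointwise. Such a map has a zero. For the last claim, the image under $h$ of a hyperbolic ball is a Euclidean ball. It is convex, so it contains the center of mass $0$.
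\end{proof}

\section{Proof of the main theorem: rigidity}\label{sec:main}

By Lemmas \ref{lem:packing to wiring} and \ref{lem:pullback}, each of the conditions (1) and (2) of Theorem \ref{thm:main} gives a wiring of $\Gamma$. So both imply (4) by the following more general result.

\begin{theorem}\label{thm:rigidity}
Let $\Gamma$ be an infinite, finitely generated amenable group with a wiring $F\colon\Gamma\to\HH^{d+1}$. Then $\Gamma$ has polynomial growth of degree at most $d$. If the degree equals $d$, then $\Gamma$ is virtually $\Z^d$.
\end{theorem}

\begin{proof}
Let $A\subset\Gamma$ be finite. By Lemma \ref{lem:balance}, after composing $F$ with an isometry we have $\sum_{x\in A}F(x)=0$; we then say that $F$ is \emph{balanced} on $A$. By \eqref{eq:gradient} and \eqref{eq:equi}, there is $n_0$ such that in this situation
\begin{equation}\label{eq:spread}
\sum_{x\in A}|F(x)|\ge\#A-C(\#A)^{1-1/d}\ge\tfrac12\#A\quad\textrm{if }\#A\ge n_0.
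\end{equation}

\medskip
\textbf{Part 1.} We show that $\#\Gamma_R\le CR^d$. This part follows familiar lines; compare \cite{MTTV,Te}.

Let $\#A=n\ge n_0$, and balance $F$ on $A$. By \eqref{eq:spread}, some coordinate $u$ of $F$ satisfies $\sum_A|u|\ge4an$, where $a:=1/(8(d+1))$. Since $\sum_Au=0$ and $|u|\le1$, for each $t\in(0,a)$ both $A\cap\{u>t\}$ and $A\cap\{u\le t\}$ have at least $an$ elements. By \eqref{eq:gradient} and \eqref{eq:equi}, the sum of $|u(x)-u(y)|$ over the edges inside $A$ is at most $Cn^{1-1/d}$. Averaging over $t$, we see that $A$ can be split into two parts, each of size at most $(1-a)n$, by cutting at most $Cn^{1-1/d}$ edges.

Fix $K\ge n_0$. By amenability there is a finite nonempty set $A$ with $\#\partial A\le K^{-1/d}\#A$. Split it repeatedly until all pieces have at most $K$ elements. When a piece of size $n>K$ is split, charge $Cn^{-1/d}$ to each of its vertices. The sizes of the pieces containing a given vertex decrease geometrically, so its total charge is at most $CK^{-1/d}$. Thus at most $CK^{-1/d}\#A$ edges are cut. It follows that one of the final pieces $P$ satisfies
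\[
\#P\le K\quad\textrm{and}\quad\#\partial P\le CK^{-1/d}\#P.
\]

Now we use the argument of Coulhon--Saloff-Coste \cite{CS}. If $|g|\le R$, then $xg\notin P$ for at most $R\,\#\partial P$ points $x\in P$. If $\#\Gamma_R\ge2K$, then for each $x\in P$ we have $xg\notin P$ for at least half of all $g\in\Gamma_R$. So $\#\Gamma_R\ge2K$ implies $\#P\le2R\,\#\partial P$, and hence $R\ge cK^{1/d}$. As $K\ge n_0$ is arbitrary, $\#\Gamma_R\le CR^d$.

\medskip
\textbf{Part 2.} Suppose that $\#\Gamma_R\asymp R^d$. By Theorem \ref{thm:nilpotent} and Lemma \ref{lem:pullback}, we can assume that $\Gamma$ is torsion-free and nilpotent. We show that it is abelian.

We begin with three estimates whose constants do not depend on the normalization of $F$. Let $r\ge1$ be an integer. For $y,y'\in x\Gamma_r$, write $y'=ys_1\cdots s_l$ with $l\le2r$, using a fixed shortest word for each element of $\Gamma_{2r}$. The corresponding path stays in $x\Gamma_{3r}$, and for a fixed word and a fixed $i$ the map $y\mapsto ys_1\cdots s_i$ is injective. With \eqref{eq:gradient}, this gives the Poincar\'e inequality
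\begin{equation}\label{eq:poincare}
\frac1{(\#\Gamma_r)^2}\sum_{y,y'\in x\Gamma_r}|F(y)-F(y')|\le\frac{Cr}{\#\Gamma_{3r}}\sum_{y\in x\Gamma_{3r}}\rho(y).
\end{equation}
Let $\mathcal M\rho(x)$ be the supremum of the averages of $\rho$ over the balls $x\Gamma_r$, $r\ge0$. In particular $\rho\le\mathcal M\rho$. Compare the averages of $F$ over the balls $x\Gamma_{2^j}$ and $y\Gamma_{2^j}$ for $2^j\le4|x^{-1}y|$. The usual telescoping of \eqref{eq:poincare} gives
\begin{equation}\label{eq:pointwise}
|F(x)-F(y)|\le C|x^{-1}y|\,\big(\mathcal M\rho(x)+\mathcal M\rho(y)\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:maximal}
\#\{\mathcal M\rho>t\}\le Ct^{-d}\quad\textrm{for all }t>0.
\end{equation}
To see this, take a finite set $E\subset\{\mathcal M\rho>t\}$, and about each of its points a ball on which the average of $\rho$ exceeds $t$. The $5$-covering lemma gives a disjoint subfamily whose union $U$ satisfies $\#E\le C\,\#U$. By \eqref{eq:equi}, we have $t\,\#U\le\sum_U\rho\le C(\#U)^{1-1/d}$. Thus $\#U\le Ct^{-d}$.

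Now let $R$ be a large integer. Let $F_R$ be the composition of $F$ with an isometry, chosen so that $F_R$ is balanced on $\Gamma_R$, and let $\rho_R$ be its gradient. Since $F_R$ has average zero on $\Gamma_R$, \eqref{eq:spread} and \eqref{eq:poincare} give
\begin{equation}\label{eq:lower}
\sum_{x\in\Gamma_{3R}}\rho_R(x)\ge c_0R^{d-1},
\end{equation}
with $c_0>0$ independent of $R$. For $0<\tau<T$, define
\[
A_R:=\{x\in\Gamma_{3R}\colon\rho_R(x)>\tau/R\ \textrm{ and }\ \mathcal M\rho_R(x)\le T/R\}.
\]
The vertices with $\rho_R\le\tau/R$ contribute at most $C\tau R^{d-1}$ to the sum in \eqref{eq:lower}. By \eqref{eq:maximal}, at most $C(R/T)^d$ vertices satisfy $\mathcal M\rho_R>T/R$. By the equi-integrability \eqref{eq:equi}, these contribute at most $CT^{1-d}R^{d-1}$. So we can fix $\tau$ and $T$, independently of $R$, such that $\sum_{A_R}\rho_R\ge c_0R^{d-1}/2$. Since $\rho_R\le T/R$ on $A_R$, we get $\#A_R\ge cR^d$.

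On $A_R$ the values of $\rho_R$ lie in boundedly many dyadic intervals, all at scale comparable to $1/R$. Apply Lemma \ref{lem:counting}(a) to the most populated one. We obtain $c_1>0$, independent of $R$, with
\begin{equation}\label{eq:large image}
\sigma\big(\{\xi\in S\colon\dist(\xi,F_R(A_R))\le C/R\}\big)\ge c_1.
\end{equation}
On the other hand, \eqref{eq:pointwise} gives
\begin{equation}\label{eq:lipschitz}
|F_R(x)-F_R(y)|\le CT\,|x^{-1}y|/R\quad\textrm{for all }x,y\in A_R.
\end{equation}

By Theorem \ref{thm:nilpotent}, there are maps $\iota_R$ from $\Gamma_{3R}$ into a fixed ball of $\GG$ such that $d_\GG(\iota_Rx,\iota_Ry)-|x^{-1}y|/R\to0$ uniformly. Along a subsequence, the sets
\[
\{(\iota_R(x),F_R(x))\colon x\in A_R\}\subset\GG\times\R^{d+1}
\]
converge in the Hausdorff distance to a compact set. By \eqref{eq:lipschitz}, the limit is the graph of a Lipschitz map $\phi\colon K\to\R^{d+1}$ with $K\subset\GG$ compact. By \eqref{eq:large image}, every neighborhood of $\phi(K)$ meets $S$ in a set of measure at least $c_1$. Since $\phi(K)$ is compact, $\sigma(\phi(K)\cap S)\ge c_1$. In particular,
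\begin{equation}\label{eq:positive}
\mathcal H^d(\phi(K))>0.
\end{equation}

Suppose that $\Gamma$ is not abelian, so that $m:=\dim\GG/[\GG,\GG]<d$. Extend $\phi$ to a Lipschitz map on $\GG$, and let $0<\eps<1$. The homomorphisms $L_x$ of Theorem \ref{thm:nilpotent} have images of dimension at most $m$. So for almost every $x$ and all small $r$, the set $\phi(B(x,r))$ has diameter at most $Cr$ and lies within distance $\eps r$ of an affine $m$-plane. It is therefore covered by $C\eps^{-m}$ balls of radius $\eps r$, and its Hausdorff content satisfies
\[
\mathcal H^d_\infty(\phi(B(x,r)))\le C\eps^{d-m}r^d.
\]
By the Vitali covering theorem, almost all of $K$ is covered by disjoint balls of this kind with $r\le1$. The remaining null set has an $\mathcal H^d$-null image, because $\phi$ is Lipschitz and $\GG$ is Ahlfors $d$-regular. Hence $\mathcal H^d_\infty(\phi(K))\le C\eps^{d-m}$. Letting $\eps\to0$ contradicts \eqref{eq:positive}. Thus $\Gamma$ is abelian, and so it is $\Z^d$.
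\end{proof}

\section{Construction of packings}\label{sec:construction}

The existence statements all come from the following version of Assouad's embedding theorem. Allowing bounded multiplicity makes it possible to take any target dimension above the Assouad dimension.

\begin{proposition}\label{prop:snowflake}
Let $0<s<\alpha d$ and $\alpha<1$. Let $Z$ be a compact metric space with $\diam Z<1$. Suppose that for all $0<r\le R$, a closed ball of radius $R$ contains at most $A(R/r)^s$ points with mutual distances at least $r$. Then there are $L\ge2$ and $C$, depending only on $A,s,\alpha,d$, and a map $f\colon Z\to\R^d$, such that:
\begin{enumerate}
\item $|f(x)-f(y)|\le Cd_Z(x,y)^\alpha$ for all $x,y\in Z$;
\item for all $k\ge0$ and $b\ge1$, a ball of radius $bL^{-\alpha k}$ contains $f(x)$ for at most $Cb^d$ points $x\in N_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will choose first $L$ and then an integer $M$, both large. The constants $C_0,C_1$ below depend on neither. Assume from the start that $L^\alpha\ge2$ and $L^{1-\alpha}\ge2$.

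\medskip
\textbf{Step 1.} For $x\in N_k$, put
\[
\psi_{k,x}(y):=\min\{1,\max\{0,2-L^kd_Z(x,y)\}\}.
\]
Given vectors $\xi_{k,x}$ in the unit ball of $\R^d$, define
\[
g_k:=L^{-\alpha k}\sum_{x\in N_k}\psi_{k,x}\,\xi_{k,x},\qquad f_k:=\sum_{j<k}g_j,\qquad f:=\lim_{k\to\infty}f_k.
\]
At each point at most $2^sA$ terms of $g_k$ are nonzero. So $|g_k|\le C_0L^{-\alpha k}$ and $\Lip g_k\le C_0L^{(1-\alpha)k}$. Summing geometric series, we get
\begin{equation}\label{eq:fk}
\Lip f_k\le C_0L^{(1-\alpha)k}\quad\textrm{and}\quad|f-f_k|\le2C_0L^{-\alpha k}.
\end{equation}
Taking $k$ with $L^{-k-1}<d_Z(x,y)\le L^{-k}$, we obtain (1) for every choice of the vectors.

Let $\mathcal Q_k$ be a partition of $\R^d$ into half-open cubes of side $L^{-\alpha k}$. By \eqref{eq:fk}, (2) follows once we arrange that, for every $k$,
\begin{equation}\label{eq:induction}
\#\{x\in N_k\colon f_k(x)\in Q\}\le M\quad\textrm{for all }Q\in\mathcal Q_k.
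\end{equation}
This holds for $k=0$, since $N_0$ is a single point.

\medskip
\textbf{Step 2.} Suppose that $f_k$ has been fixed and satisfies \eqref{eq:induction}. Choose the vectors $\xi_{k,x}$, $x\in N_k$, independently and uniformly in the unit ball. For $Q\in\mathcal Q_{k+1}$, put
\[
X_Q:=\#\{y\in N_{k+1}\colon f_{k+1}(y)\in Q\},\qquad I_Q:=\{x\in N_k\colon\dist(f_k(x),Q)\le3C_0L^{-\alpha k}\}.
\]
By \eqref{eq:induction}, $\#I_Q\le C_1M$. Also, each $x\in N_k$ belongs to $I_Q$ for at most $C_1L^{\alpha d}$ cubes $Q$.

If $d_Z(x,y)\le2L^{-k}$, then by \eqref{eq:fk} we have $|f_{k+1}(y)-f_k(x)|\le3C_0L^{-\alpha k}$ for every choice of the vectors. So if $y$ can be mapped into $Q$ at all, then every $x\in N_k$ with $\psi_{k,x}(y)\ne0$ belongs to $I_Q$. This has three consequences:
\begin{itemize}
\item $X_Q$ depends only on the vectors $\xi_{k,x}$ with $x\in I_Q$;
\item changing one of these vectors changes $X_Q$ by at most $A(2L)^s$;
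\item at most $C_1MA(2L)^s$ points $y\in N_{k+1}$ can be mapped into $Q$.
\end{itemize}

For each $y$ there is $x\in N_k$ with $\psi_{k,x}(y)=1$. Conditionally on the other vectors, $f_{k+1}(y)$ is then uniformly distributed in a ball of radius $L^{-\alpha k}$. So it lies in $Q$ with probability at most $C_1L^{-\alpha d}$. As $s<\alpha d$, we can fix $L$ so large that
\[
\EE X_Q\le C_1^2A\,2^sL^{s-\alpha d}M\le M/2.
\]
By Lemma \ref{lem:probability}(a), the event $X_Q>M$ has probability at most
\[
\exp\left(-\frac{M}{2C_1A^2(2L)^{2s}}\right).
\]
It shares variables with at most $C_1^2L^{\alpha d}M$ other such events, and only finitely many cubes have $I_Q\ne\emptyset$. The probability decays exponentially in $M$, while the number of dependencies grows linearly. So for a sufficiently large $M$, independent of $k$, Lemma \ref{lem:probability}(b) gives a choice of the vectors with $X_Q\le M$ for all $Q$. This is \eqref{eq:induction} for $k+1$.
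\end{proof}

To obtain actual tangencies, we route the edges along disjoint grids. This is an elementary instance of the thick embeddings studied in \cite{BH}.

\begin{lemma}\label{lem:grid}
Let $d\ge3$. A graph $G$ with a regular map to $\R^d$ is quasi-isometric to the tangency graph of a packing of congruent balls in $\R^d$.
\end{lemma}

\begin{proof}
After rounding we have a regular map $f\colon G\to\Z^d$. Take an integer $D$ with $|f(v)-f(w)|_\infty<D$ for all adjacent $v,w$, and orient the edges. Since $f$ is regular, we can color the vertices and edges with finitely many colors $0,\dots,P-1$ so that:
\begin{itemize}
\item no color is used for both a vertex and an edge;
\item distinct vertices with $|f(v)-f(w)|_\infty\le2D$ have different colors;
\item distinct edges whose initial vertices have the same image have different colors.
\end{itemize}

For a vertex $v$ of color $a$, let $K_v$ be the subgraph of $\Z^d$ induced by the points $x$ that have at least $d-1$ coordinates congruent to $a$ modulo $P$ and satisfy
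\[
|x-Pf(v)-(a,\dots,a)|_\infty\le PD.
\]
This is a connected piece of a cubical grid, of bounded size. The graphs $K_v$ are pairwise disjoint. For different colors this holds because $2(d-1)>d$, and for equal colors the defining boxes are disjoint.

Let $e$ be an edge from $v$ to $w$, and let $a,b,c$ be the colors of $v,w,e$. Let $J_e$ be the lattice path from $Pf(v)+(c,a,\dots,a)$ to $Pf(v)+(c,b,\dots,b)$ that changes the coordinates $2,\dots,d$ monotonically, one after another. It starts in $K_v$ and ends in $K_w$. Its first coordinate is congruent to $c$, which is not a vertex color. So a point of $J_e$ can lie in some $K_u$ only if its last $d-1$ coordinates are congruent to each other. As $d-1\ge2$, this happens only at the endpoints. Two different paths $J_e$ either lie in disjoint cubes $Pf(v)+[0,P-1]^d$ or have different first coordinates. Hence they are disjoint.

The union $G'$ of the graphs $K_v$ and the paths $J_e$ is therefore quasi-isometric to $G$. Dilate $G'$ by the factor $2$ and subdivide each edge once. The result is an induced subgraph of $\Z^d$, so it is the tangency graph of the balls of diameter $1$ centered at its vertices.
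\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have seen that each of (1) and (2) implies (4). Condition (3) implies (1), by taking unit balls about the image points. It implies (2), by identifying $\R^d$ with a horosphere. For $d\ge3$ it implies (5) by Lemma \ref{lem:grid}, and (5) implies (1) trivially.

It remains to show that (4) implies (3). This is clear if $\Gamma$ is virtually $\Z^d$. Suppose that $\#\Gamma_R\asymp R^s$ with $s<d$, and fix $\alpha\in(s/d,1)$. By volume comparison, all subsets of $\Gamma$, with any multiple of the word metric, satisfy the counting hypothesis of Proposition \ref{prop:snowflake} with the same $A$.

Given $R$, choose $k$ with $L^k>2R$, and apply the proposition to $Z=\Gamma_R$ with the word metric multiplied by $L^{-k}$. Then $N_k=\Gamma_R$. So the map $L^{\alpha k}(f-f(1))$ is $C$-Lipschitz for the word metric, and each open unit ball contains the images of at most $C$ points. Here $C$ does not depend on $R$. A pointwise limit of these maps along a sequence $R\to\infty$ is a regular map $\Gamma\to\R^d$.
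\end{proof}

\section{Hyperbolic groups, examples and applications}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thm:hyperbolic}]
Write $Z=\partial\Gamma$.

\medskip
\textbf{Part 1.} Suppose that $\Cdim\partial\Gamma<d$. Choose an Ahlfors $s$-regular metric on $Z$ that is quasisymmetrically equivalent to a visual metric, with $s<d$ and $\diam Z<1$. Let $\alpha\in(s/d,1)$, and let $L$ and $f$ be given by Proposition \ref{prop:snowflake}. We construct a quasi-packing of the filling with parameter $L$, by placing the balls in holes of $E:=f(Z)$.

Fix a vertex $(k,x)$ and put $D:=B(f(x),L^{-\alpha k})$. By (1) and (2) of the proposition, the preimage of $B(f(x),2L^{-\alpha k})$ is covered by at most $C$ balls of radius $L^{-k}$. For any $j\ge1$ it is thus covered by $CL^{sj}$ balls of radius $L^{-k-j}$, and their images have diameter at most $CL^{-\alpha(k+j)}$. Hence the points of $D$ within distance $L^{-\alpha(k+j)}$ of $E$ occupy at most the fraction $CL^{(s-\alpha d)j}$ of its volume. Fix $j$, independently of the vertex, so that this fraction is less than $1$. Then there is $z\in D$ with $\dist(z,E)\ge L^{-\alpha(k+j)}$. Put
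\[
B_{(k,x)}:=B\big(z,\tfrac12L^{-\alpha(k+j)}\big).
\]

On this ball we have $\dist(\cdot,E)\asymp L^{-\alpha k}$. So each point of $\R^d$ lies in balls from at most $C$ levels $k$, and by (2) in at most $C$ balls from each level. Adjacent vertices have comparable radii, and by (1) their centers are at distance at most $C$ times these radii. Thus we have a quasi-packing.

The wiring $v\mapsto(z_v,r_v)$ of Lemma \ref{lem:packing to wiring} is now Lipschitz, so it is a regular map to $\HH^{d+1}$. As the filling is quasi-isometric to $\Gamma$, this proves the sufficiency and the last claim.

\medskip
\textbf{Part 2.} Suppose that $\Gamma$ quasi-packs in $\R^d$. Take a visual metric on $Z$ and the filling with $L=2$. By Lemmas \ref{lem:packing to wiring} and \ref{lem:pullback}, the filling has a wiring $F$ of finite energy. Fix $\delta$ as in Theorem \ref{thm:modulus}. For a curve $\gamma$ with $\diam\gamma\ge\delta$, put
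\[
V_k(\gamma):=\{(k,x)\colon x\in N_k,\ B(x,2^{-k})\cap\gamma\ne\emptyset\}.
\]
We claim that there are $k_0$ and $c>0$, independent of $\gamma$, such that
\begin{equation}\label{eq:admissible}
\diam F(V_k(\gamma))\ge c\quad\textrm{for all }k\ge k_0,
\end{equation}
where the diameter is Euclidean.

Pass to a subcurve whose endpoints are at distance at least $\delta$, and let $\xi_0$ be its initial point. For $t$ uniformly distributed in $[0,\delta]$, let $\xi_t$ be the first point of the subcurve at distance $t$ from $\xi_0$. Let $v_k:=(k,x)$, where $x$ is the first point of $N_k$, in a fixed ordering, with $d_Z(x,\xi_t)<2^{-k}$. Then $v_k\in V_k(\gamma)$, and $v_k$ is adjacent to $v_{k+1}$. Each value of $v_k$ is taken with probability at most $2^{1-k}/\delta$. Apply Lemma \ref{lem:counting}(b) and \eqref{eq:gradient} to the wiring $hF$, where $h$ is any isometry. We get
\[
\EE|hF(v_k)-hF(v_{k+1})|\le C2^{-k/d}\quad\textrm{and}\quad\EE\big(1-|hF(v_k)|\big)\le C2^{-k/d},
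\]
with $C$ independent of $h$ and $\gamma$.

Fix $k_0$ with $\sum_{k\ge k_0}C2^{-k/d}\le1/4$. By Lemma \ref{lem:balance}, choose $h$ with $\EE\,hF(v_{k_0})=0$. Then for all $k\ge k_0$,
\[
|\EE\,hF(v_k)|\le\tfrac14\quad\textrm{and}\quad\EE|hF(v_k)|\ge\tfrac34.
\]
So $\diam hF(V_k(\gamma))\ge1/2$. The isometry $h$ depends on $\gamma$. However, level $k_0$ of the filling is finite, so by Lemma \ref{lem:balance} the point $h^{-1}(0)$ lies in a hyperbolic ball that does not depend on $\gamma$. Hence $h$ is Lipschitz in the Euclidean metric with a constant independent of $\gamma$. This proves \eqref{eq:admissible}.

Since $\gamma$ is connected, $V_k(\gamma)$ spans a connected subgraph. So \eqref{eq:gradient} and \eqref{eq:admissible} give $\sum_{v\in V_k(\gamma)}\rho(v)\ge c$ for all $k\ge k_0$. Therefore
\[
M_d(k)\le C\sum_{x\in N_k}\rho(k,x)^d.
\]
The right-hand side tends to $0$, because the energy is finite. Theorem \ref{thm:modulus} now gives $\Cdim\partial\Gamma<d$.
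\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank one}]
The space $X$ is quasi-isometric to a cocompact lattice in its isometry group. This lattice is a one-ended hyperbolic group, and its boundary has an Ahlfors $Q(X)$-regular visual metric. If $Q(X)<d$, Theorem \ref{thm:hyperbolic} gives a regular map $X\to\HH^{d+1}$. The case $X=\HH^{d+1}$ is trivial.

Conversely, suppose that there is a regular map $X\to\HH^{d+1}$. The horospherical group of $X$ is nilpotent with rational structure constants, so it contains a cocompact lattice $\Lambda$. The growth degree of $\Lambda$ is $Q(X)$, and $\Lambda$ is virtually abelian only if $X$ is a real hyperbolic space. Since $\Lambda$ acts properly by isometries on $X$, its orbit map is regular. Composing, we obtain a regular map $\Lambda\to\HH^{d+1}$. By Theorem \ref{thm:main}, either $Q(X)<d$, or $\Lambda$ is virtually $\Z^d$. In the latter case $X=\HH^{d+1}$.
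\end{proof}

\begin{example}
The integer Heisenberg group of dimension $2n+1$ has growth degree $2n+2$ and is not virtually abelian. By Theorem \ref{thm:main}, it is quasi-isometric to the tangency graph of a sphere packing in $\R^d$ exactly when $d\ge2n+3$. It has no coarse embedding in $\HH^{2n+3}$.

A virtually nilpotent group of growth degree at most $3$ is virtually abelian. So the infinite, finitely generated amenable groups that quasi-pack in $\R^4$ are exactly the virtually abelian groups of rank at most $4$.
\end{example}

\begin{example}
Let $\Gamma$ be a cocompact lattice in the right-angled Fuchsian building whose chambers are $p$-gons, $p\ge5$, with $q\ge3$ chambers along each edge. Its boundary is a Menger curve, and by Bourdon \cite{Bo} its conformal dimension is
\[
Q=1+\frac{\log(q-1)}{\operatorname{arccosh}((p-2)/2)}.
\]
By Theorem \ref{thm:hyperbolic}, the least dimension in which $\Gamma$ quasi-packs is $\lfloor Q\rfloor+1$. This is arbitrarily large for large $q$, although all these buildings are two-dimensional.
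\end{example}

\begin{thebibliography}{MTTV}

\bibitem[AS]{AS} N. Alon and J. Spencer, \textit{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem[BH]{BH} B. Barrett and D. Hume, \textit{Thick embeddings of graphs into symmetric spaces via coarse geometry}, Trans. Amer. Math. Soc. 378 (2025).

\bibitem[BC]{BC} I. Benjamini and N. Curien, \textit{On limits of graphs sphere packed in Euclidean space and applications}, European J. Combin. 32 (2011), 975--984.

\bibitem[BS]{BS} I. Benjamini and O. Schramm, \textit{Lack of sphere packing of graphs via nonlinear potential theory}, J. Topol. Anal. 5 (2013), 1--11.

\bibitem[BST]{BST} I. Benjamini, O. Schramm, and \'A. Tim\'ar, \textit{On the separation profile of infinite graphs}, Groups Geom. Dyn. 6 (2012), 639--658.

\bibitem[BoS]{BoS} M. Bonk and O. Schramm, \textit{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000), 266--306.

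\bibitem[Bo]{Bo} M. Bourdon, \textit{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997), 245--268.

\bibitem[BK]{BK} M. Bourdon and B. Kleiner, \textit{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. 7 (2013), 39--107.

\bibitem[BP]{BP} M. Bourdon and H. Pajot, \textit{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003), 85--108.

\bibitem[CP]{CP} M. Carrasco Piaggio, \textit{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 495--548.

\bibitem[CS]{CS} T. Coulhon and L. Saloff-Coste, \textit{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993), 293--314.

\bibitem[Gr]{Gr} M. Gromov, \textit{Groups of polynomial growth and expanding maps}, Publ. Math. Inst. Hautes \'Etudes Sci. 53 (1981), 53--73.

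\bibitem[Hei]{Hei} J. Heinonen, \textit{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem[Her]{Her} J. Hersch, \textit{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B 270 (1970), A1645--A1648.

\bibitem[HMT1]{HMT1} D. Hume, J. Mackay, and R. Tessera, \textit{Poincar\'e profiles of groups}, Rev. Mat. Iberoam. 36 (2020), 1835--1886.

\bibitem[HMT2]{HMT2} D. Hume, J. Mackay, and R. Tessera, \textit{Poincar\'e profiles of Lie groups and a coarse geometric dichotomy}, Geom. Funct. Anal. 32 (2022), 1063--1133.

\bibitem[KL]{KL} R. Krauthgamer and J. R. Lee, \textit{The intrinsic dimensionality of graphs}, Combinatorica 27 (2007), 551--585.

\bibitem[LZ]{LZ} P. Lahti and X. Zhou, \textit{Quasiconformal and Sobolev mappings in non-Ahlfors regular metric spaces}, arXiv preprint, 2021.

\bibitem[Lee]{Lee} J. R. Lee, \textit{Discrete uniformizing metrics on distributional limits of sphere packings}, Geom. Funct. Anal. 28 (2018), 1091--1130.

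\bibitem[McD]{McD} C. McDiarmid, \textit{On the method of bounded differences}, Surveys in combinatorics, London Math. Soc. Lecture Note Ser. 141, Cambridge Univ. Press, 1989, 148--188.

\bibitem[MTTV]{MTTV} G. Miller, S.-H. Teng, W. Thurston, and S. Vavasis, \textit{Separators for sphere-packings and nearest neighbor graphs}, J. ACM 44 (1997), 1--29.

\bibitem[NN]{NN} A. Naor and O. Neiman, \textit{Assouad's theorem with dimension independent of the snowflaking}, Rev. Mat. Iberoam. 28 (2012), 1123--1142.

\bibitem[Pa83]{Pa83} P. Pansu, \textit{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983), 415--445.

\bibitem[Pa89]{Pa89} P. Pansu, \textit{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989), 1--60.

\bibitem[Pa21]{Pa21} P. Pansu, \textit{Large scale conformal maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 831--887.

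\bibitem[Te]{Te} R. Tessera, \textit{On coarse embeddings of amenable groups into hyperbolic graphs}, arXiv preprint, 2020.

\end{thebibliography}
\end{document}
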